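# Every (3k−2)-connected graph is k-linked when k is large

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(k)$ be the least integer such that every $f(k)$-connected graph is $k$-linked. The known bounds were $3k-2\le f(k)\le 10k$. We prove that $f(k)=3k-2$ for all sufficiently large $k$. The main step is an asymptotic form of Thomassen's conjecture for large graphs: for large $k$, every $(2+\varepsilon)k$-connected graph with at least $C(\varepsilon)k$ vertices is $k$-linked.

## 1. Introduction

A graph with at least $2k$ vertices is *$k$-linked* if, for all distinct vertices $s_1,t_1,\dots,s_k,t_k$, it has disjoint paths joining $s_i$ to $t_i$. It is *$k$-ordered* if any $k$ vertices lie on a cycle in any prescribed order.

Sárközy and Selkow [14] found the minimum degree that forces such a cycle to exist and be Hamiltonian. Their extremal graph fails because it has a small vertex cut. Behind their result lies an older question: how much connectivity is needed to join prescribed vertices in a prescribed pattern?

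Jung [7] and Larman and Mani [9] proved in 1970 that $f(k)$ exists. Robertson and Seymour [13] obtained $f(k)=O(k\sqrt{\log k})$. This was improved to $22k$ by Bollobás and Thomason [3], to $12k$ by Kawarabayashi, Kostochka and Yu [8], and to $10k$ by Thomas and Wollan [15]. The last is the best previous bound I know.

Thomassen [16] conjectured that $2k+2$ suffices. Jørgensen (see [5]) observed that $K_{3k-1}$ minus a matching of size $k$ is $(3k-3)$-connected and not $k$-linked, so $f(k)\ge 3k-2$. We show that this example is extremal.

**Theorem 1.** *For all sufficiently large $k$, every $(3k-2)$-connected graph is $k$-linked. Hence $f(k)=3k-2$.*

Thomassen's conjecture may still hold for graphs with many vertices. Fröhlich, Kawarabayashi, Müller, Pott and Wollan [5] proved that sufficiently large $(2k+3)$-connected graphs of bounded tree-width are $k$-linked. They report that Norin and Thomas have indicated a way to obtain this without the tree-width assumption; I know of no published proof. We prove the asymptotic form of the conjecture for all graphs, assuming only linearly many vertices.

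**Theorem 2.** *For every $\varepsilon>0$ there is $C$ such that, for $k\ge C$, every $(2+\varepsilon)k$-connected graph with at least $Ck$ vertices is $k$-linked.*

The constant 2 is optimal, since $k$-linked graphs are $(2k-1)$-connected.

The graphs in both theorems are also $k$-ordered. More generally, they contain a subdivision, with prescribed branch vertices, of every graph with $k$ edges and no isolated vertices. To see this, replace a branch vertex of degree $d$ by itself and $d-1$ private neighbours, and link.

Some lower bound on $k$ is needed in Theorem 1, since $f(2)=6$. Ours is very large and is not computed. I do not claim that the resulting bounds for $k$-ordered graphs are optimal.

**Plan and credits.** Section 3 proves Theorem 1 for graphs with $O(k)$ vertices. Theorem 2 with $\varepsilon=1/2$ covers the remaining graphs. To prove Theorem 2, we show that a counterexample contains a long, well-connected "tube" (Sections 4–8), and then link the terminals inside it (Section 9).

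Several ideas are adapted from earlier work: shortest partial linkages [15], minimal-set arguments [10], ball growing [12], assembling a dense minor from pieces [11], connectivity under vertex sampling [4], and moving tokens along a linear decomposition [2, 5].

## 2. Conventions and quoted results

For a vertex set $R$, let $N(R)$ be the set of vertices outside $R$ with a neighbour in $R$, and let $N[R]=R\cup N(R)$. The *density* of a graph is its number of edges divided by its number of vertices. A *linkage problem* consists of a set $S$ of $2k$ *terminals*, divided into $k$ pairs of *mates*.

Constants never depend on $k$ or on the graph, and $k$ is large in terms of all constants. We omit rounding when it is immaterial. "Whp" means with probability tending to 1 as $k\to\infty$.

Besides the theorems of Menger, Hall, König and Ramsey and the Chernoff–Hoeffding bounds, we use the following.

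* **(A)** [10] A graph of average degree at least $4r$ has an $r$-connected subgraph.
* **(B)** [15] Every $10r$-connected graph is $r$-linked. Pairs consisting of one vertex taken twice are allowed, since such vertices can be deleted first.
* **(C)** [3] A graph of density $d\ge3$ has a minor $H$ with $2\delta(H)\ge |H|+0.3d-2$ (this form is stated in [11]). A $2k$-connected graph with a minor $H$ satisfying $2\delta(H)\ge|H|+4k-2$ is $k$-linked. Here $\delta(H)$ is the minimum degree.
* **(D)** [1] An $n$-vertex graph with no $K_h$ minor has a set of at most $h^{3/2}n^{1/2}$ vertices whose deletion leaves components of order at most $2n/3$.
* **(E)** [6] If the vertices of a graph of maximum degree at most $\Delta$, where $\Delta\ge1$, are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.

## 3. Graphs with O(k) vertices

In this section $G$ carries a linkage problem and $R=V(G)\setminus S$. A *terminal path* joins two mates and has its interior in $R$.

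**Lemma 3.1.** *For every constant $C$ there is a constant $c$ with the following property. If $G$ is $2.5k$-connected, $|G|\le Ck$, and every vertex of $R$ has degree at least $3k+c$, then the problem has a solution.*

*Proof.* Put $q=4^{\lceil 3C\rceil+1}$ and $c=100Cq$. We show by induction on $j$ that the first $j$ pairs are joined by disjoint terminal paths $P_1,\dots,P_j$ that leave some vertex of $R$ unused. Call the unused vertices of $R$ *free*.

Suppose $j<k$, and choose the paths with minimum total order. A free vertex has at most three neighbours on each $P_i$, since otherwise it gives a shortcut. So it has at least $c$ free neighbours. By (A), there is a $25Cq$-connected subgraph $L$ on free vertices. Let $A\supseteq V(L)$ be the set of vertices with at least $3q$ neighbours in $L$. Then $3k|L|\le |A||L|+3qCk$, so $|A|\ge2.5k$.

A vertex is *inner* for a set $W$ if it is free or lies on some $P_i$ strictly between two vertices of $W$. A *system* is a family of disjoint paths, each meeting $A$ exactly in its first vertex. Their last vertices are its *tips*. A system is *sound* if each of its non-tip vertices is inner for its vertex set.

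*Claim.* Let $s$ be an unlinked terminal and $Z$ a set of at most $q$ other vertices. Some sound system with at most $q$ vertices avoids $Z$ and has $s$ as a tip.

We may assume $s\notin A$. Take $2.4k$ disjoint $A$–$N(s)$ paths in $G-Z-s$, and put a marker at the start of each. At any time, at most $2k$ markers (two per pair) are not inner for the set of marked vertices. Proceed in rounds. If an inner marker is at the end of its path, move it to $s$ and stop. Otherwise advance every inner marker one step. Each round before the last advances at least $0.4k$ markers, so there are at most $2.5C+1$ rounds.

By induction, a vertex marked after $m$ rounds lies in a sound system that consists of initial segments of these paths and has at most $4^m$ vertices. Indeed, suppose a marker moves from $x$ to $y$. Take the system for $x$, together with those for the two markers flanking $x$ if $x$ is not free, and add $y$. This proves the claim.

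Let $s,t$ be the next pair. Apply the claim to $s$ with $Z=\{t\}$, and then to $t$ with $Z$ the vertex set of the first system. The union is a sound system $\mathcal Q$ with at most $2q$ vertices.

Call $P_i$ *active* if it contains at least two vertices of $\mathcal Q$. The first and last of these are not inner, so they are tips. Discard the part of $P_i$ between them, and continue from each of the two tips back along $\mathcal Q$ to $A$. Continue in the same way from $s$ and $t$. Every vertex added is inner, so it is free or was discarded.

We have routed at most $2q$ terminals disjointly to $A$, avoiding the inactive paths and the other terminals. These routes meet $L$ only at their ends. Extend each route that does not end in $L$ by one edge, so that all end at distinct vertices of $L$. Keep one other vertex of $L$ free, and join the mates in the rest of $L$ by (B). ∎

To remove the constant $c$, we will first link a few pairs at a cost of less than 3 per pair in every degree.

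**Lemma 3.2.** *For every constant $C$ there is $\eta>0$ with the following property. Let $G$ be $(3-\eta)k$-connected, let $2.005k\le|R|\le Ck$, and let $w:R\to(0,\infty)$. Then the interior of some terminal path has weight at most $(1-\eta)w(R)/k$.*

*Proof.* Let $\theta=1/1000$, let $\rho>0$ be small in terms of $C$, and put $\eta=\theta\rho/3$. Normalise $w(R)=k$, and suppose the conclusion fails.

Fix a terminal $s$. For $x\in R$, let $d(x)$ be the least weight of the interior of an $s$–$x$ path with interior in $R$. Put $I(x)=[d(x),d(x)+w(x)]$. Adjacent vertices have intersecting intervals.

There are $(1-\eta)k$ internally disjoint terminal paths from $s$, and the intervals on each cover $[0,1-\eta]$. The intervals have total length $k$. So the points lying in more than $(1+\theta)k$ intervals have measure at most $2\eta/\theta<\rho$. Call all other real numbers *sparse*.

For $a\le b$, choose sparse points $a'\in[a-\rho,a)$ and $b'\in(b,b+\rho]$. Let $Q=Q_s(a,b)$ be the set of $x$ with $I(x)\subseteq(a',b')$. The interval of each vertex of $N(Q)\cap R$ contains $a'$ or $b'$. Hence
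$$|N(Q)\cap R|\le2(1+\theta)k,\qquad\text{and}\qquad |N(Q)\cap R|\le(1+\theta)k\ \text{ if }a=0.\tag{1}$$
Let $x$ be a vertex of minimum weight $w_0$.

*Case 1: $w_0\le10\rho$.* For $0\le m\le 2C+2$, put $r_m=10\rho\cdot5^m$. Let $Y_m$ be the set of vertices reached from $x$ by a path in $G[R]$ of total weight at most $r_m$. Since $2r_m<1-\eta$, the set $Y_m$ is adjacent to at most one terminal of each pair. In particular $N[Y_m]\neq V(G)$, so $|N(Y_m)|\ge(3-\eta)k$.

If $Y_m$ is adjacent to a terminal $s$, put $Q=Q_s(0,2r_m)$. Otherwise take any $s$ and put $Q=Q_s(d(x)-r_m,d(x)+r_m)$. In both cases $Y_m\subseteq Q$, and (1) gives $|N(Y_m)\setminus Q|\le2(1+\theta)k$. So $|N(Y_m)\cap Q|\ge k/2$. These vertices have weight at most $2r_m+2\rho$ and therefore lie in $Y_{m+1}$. Thus $|Y_{m+1}|\ge|Y_m|+k/2$ at every step, contradicting $|R|\le Ck$.

*Case 2: $w_0>10\rho$.* Take any $s$ and $[a,b]=I(x)$. By (1) and connectivity, $Q_s(a,b)$ is adjacent to a terminal. So, changing $s$, we may assume that $s$ has a neighbour in $R$ of weight at most $w_0+2\rho$. Then $Q=Q_s(0,w_0+2\rho)$ is nonempty.

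Every interval of $Q$ contains $[3\rho,w_0]$, and hence a common sparse point. So $|Q|\le(1+\theta)k$, and by (1), $N[Q]$ does not contain $R$. By connectivity, $Q$ is adjacent to all but at most $2\theta k$ terminals.

Two vertices of $Q$ have total weight at most $2/2.005+6\rho<1-\eta$. In particular, no vertex of $Q$ is adjacent to two mates. Counting degrees, each vertex of $Q$ has at least $(1-2\theta)k$ neighbours in $Q$ and at least $(1-3\theta)k$ in $S$.

So at least $(1-6\theta)k$ pairs send at least $|Q|/2$ edges to $Q$. Choose such a pair with both terminals adjacent to $Q$. One terminal has at least $|Q|/4$ neighbours in $Q$. The other has a neighbour in $Q$, and this neighbour is adjacent to all but $3\theta k$ vertices of $Q$. We obtain a terminal path whose interior consists of two vertices of $Q$, a contradiction. ∎

**Lemma 3.3.** *Let $C$ be a constant. If $G$ is $(3k-2)$-connected and $2.01k\le|R|\le Ck$, then the problem has a solution.*

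*Proof.* Take $\eta$ from Lemma 3.2 for $2C$. Put $\xi=\eta/10$ and $\zeta=\xi^2/(10(C+2))$. For each $v\in R$, fix a set $N_v$ of $3k-2$ neighbours. We choose and delete $\lfloor\sqrt k\rfloor$ terminal paths in turn, each with at most $\ell=3/\zeta$ vertices.

We claim that at each step, for every probability distribution $\mu$ on $R$, we can choose the next path $P$ so that
$$\mathbb E_{v\sim\mu}|N_v\cap V(P)|\le3-\xi^2/2.\tag{2}$$
Give each remaining vertex $x$ the weight $w(x)=\zeta+\mu\{v:x\in N_v\}$. It suffices to find a terminal path of total weight at most $3-\xi^2/2$.

Suppose $k'$ pairs remain. Let $\sigma_i$ be the weight of the $i$th pair, $\sigma$ the mean of the $\sigma_i$, and $\rho k'$ the weight of the remaining nonterminals. Then $\sigma+\rho\le3+\xi^2/10+o(1)$ and $\rho\ge1-o(1)$. By Menger's theorem, pair $i$ has a terminal path of weight at most $\sigma_i+\rho+o(1)$. This suffices if some $\sigma_i\le\sigma-\xi^2$.

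Otherwise, by Markov's inequality, at most $\xi k'$ pairs have $\sigma_i>\sigma+\xi$. Delete them and apply Lemma 3.2. This gives a terminal path of weight at most
$$\sigma+\xi+\frac{1-10\xi}{1-\xi}\rho\le\sigma+\rho-7\xi,$$
which proves the claim.

Let $a(v)$ be the number of vertices of $N_v$ deleted so far, and put $\lambda=\xi^2/(4\ell^2)$. Take $\mu(v)$ proportional to $e^{\lambda a(v)}$. For $0\le x\le \ell$ we have $e^{\lambda x}\le1+\lambda x+\lambda^2\ell^2$. So by (2), each step multiplies $\sum_v e^{\lambda a(v)}$ by at most $e^{\lambda(3-\xi^2/4)}$.

After $t=\lfloor\sqrt k\rfloor$ steps, every $a(v)$ is at most $(3-\xi^2/4)t+O(\log k)$. Every remaining nonterminal therefore has degree at least $3(k-t)+\Omega(\sqrt k)$. Apply Lemma 3.1. ∎

**Lemma 3.4.** *Suppose $G$ has minimum degree at least $3k-2$, $|R|\le2.01k$, and every terminal path has at least four vertices. Then the problem has a solution.*

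*Proof.* Let $A_i,B_i$ be the neighbourhoods in $R$ of the two terminals of pair $i$. They are disjoint, and each has size at least $k$. Any set of more than $k$ terminals contains two mates, so Hall's theorem gives distinct representatives $a_i\in A_i$, $b_i\in B_i$. Choose them so that as many pairs $a_i,b_i$ as possible are adjacent, and suppose $a_1,b_1$ are not.

A vertex of $R$ has at most $k$ neighbours in $S$, so it is adjacent to all but at most $0.02k$ vertices of $R$. It also has at least $0.98k$ neighbours in $S$.

For $u\in\{a_1,b_1\}$, let $X_u$ be the set of representatives $y$ of other pairs that $u$ can replace. This means that $u$ is adjacent to the terminal represented by $y$ and to the other representative of that pair. Then $|X_u|\ge0.95k$.

If $|X_{a_1}\cap A_1|\ge0.1k$, exchange $a_1$ with a neighbour of $b_1$ in this set. Argue symmetrically if $|X_{b_1}\cap B_1|\ge0.1k$. Otherwise $X_{a_1}\cap B_1$ and $X_{b_1}\cap A_1$ both have size at least $0.8k$. Choose adjacent vertices $y$ and $z$ from these two sets, representing different pairs. Replace them by $a_1$ and $b_1$, and give $z,y$ to pair 1. In each case the number of adjacent pairs increases, a contradiction. ∎

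**Proof of Theorem 1 when $|G|=O(k)$.** If $|G|=3k-1$, then $G$ is complete. Otherwise write $|R|=k+c$ with $c\ge0$. Each vertex is nonadjacent to at most $c+1$ others.

Suppose $c<k/2$. Nonadjacent mates have at least $k-c\ge c+1$ common neighbours in $R$. Among any $c+2$ pairs, each vertex of $R$ is a common neighbour of some pair. Hall's theorem gives a solution.

Suppose $c\ge k/2$. Repeatedly delete terminal paths with at most three vertices. When $k'$ pairs remain, the graph is $(3k'-2)$-connected and has at least $k'+k/2$ nonterminals. Stop when there are at least $2.01k'$ nonterminals or no such path remains. Then $k'\ge k/3$, and Lemma 3.3 or Lemma 3.4 applies. ∎

## 4. Many sets attached to a small set

We now begin the proof of Theorem 2. Fix $0<\varepsilon\le1/100$. **For the rest of the paper, $G=(V,E)$ is $(2+10\varepsilon)k$-connected and carries a linkage problem $S$ with no solution. Both $k$ and $|V|/k$ are large in terms of all constants.** We derive a contradiction using finitely many constants, each determined by $\varepsilon$.

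By (C),
$$G\text{ has no minor of density at least }20k.\tag{3}$$

**Lemma 4.1.** *For every constant $b\ge1$ there is $\mu>0$ with the following property. Let $|X|\le bk$. Let $\mathcal D$ be a nonempty family of disjoint subsets of $V\setminus X$, each with at least $(2+5\varepsilon)k$ neighbours in $X$. Then there are $A\subseteq X$ and $\mathcal D'\subseteq\mathcal D$ with $|\mathcal D'|\ge\mu|\mathcal D|$ such that:*

1. *Every member of $\mathcal D'$ has at most $\varepsilon k$ neighbours in $X\setminus A$.*
2. *Let $F$ be the graph on $A$ that joins two vertices when at least $\mu|\mathcal D'|$ members of $\mathcal D'$ are adjacent to both. After deleting any set of at most $\varepsilon k$ vertices, $F$ is $k$-linked by paths of length at most two.*

*Proof.* Put $\tau=\varepsilon/(4b)$ and $\mu=(\tau/2)^{2b/\varepsilon}\le\tau^2$. Start with $A=X$ and $\mathcal D'=\mathcal D$.

Suppose there are $\mathcal D''\subseteq\mathcal D'$ and $B\subseteq A$, with $|\mathcal D''|\ge\tau|\mathcal D'|$ and $|B|\ge\varepsilon k/2$, such that each vertex of $B$ is adjacent to at most $\tau|\mathcal D''|$ members of $\mathcal D''$. Then delete $B$ from $A$, and replace $\mathcal D'$ by the members of $\mathcal D''$ with at most $2\tau|B|$ neighbours in $B$. These form at least half of $\mathcal D''$. Repeat while possible. There are at most $2b/\varepsilon$ steps, and each surviving member loses at most $2\tau bk=\varepsilon k/2$ neighbours.

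Now fewer than $\varepsilon k/2$ vertices of $A$ are adjacent to at most $\tau|\mathcal D'|$ members. Delete these too. This gives statement 1. For $x\in A$, take $\mathcal D''$ to be the members adjacent to $x$. The stopping condition shows that $x$ has fewer than $\varepsilon k/2$ non-neighbours in $F$.

Consider $k$ disjoint pairs in $A$, of which $j$ are nonadjacent in $F$. Averaging $|N(D)\cap A|$ over $\mathcal D'$ gives $(2+4\varepsilon)k\le|A|-(1-\mu)j$. So $|A|\ge2k+j+3\varepsilon k$. We can therefore choose distinct common neighbours for these $j$ pairs greedily, avoiding the $2k$ paired vertices and any $\varepsilon k$ deleted ones. ∎

For $X\subseteq V$, let $X^*$ consist of $X$ and all vertices with at least $(2+6\varepsilon)k$ neighbours in $X$. Every vertex outside $X^*$ has at least $4\varepsilon k$ neighbours outside $X$.

**Lemma 4.2.** *There is a constant $K\ge1$ such that $|X^*|\le K|X|$ for all $X\subseteq V$.*

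*Proof.* Let $Y=X^*\setminus X$, and suppose $|Y|/|X|$ exceeds a sufficiently large constant. For each $y\in Y$, fix a set $N_y\subseteq X$ of $d=\lceil(2+6\varepsilon)k\rceil$ neighbours. Let $c(x,x')$ count the sets $N_y$ containing both $x$ and $x'$. Call this pair *heavy* if $c(x,x')\ge d$, and *light* otherwise.

Contract each $y$ into an independent random vertex of $N_y$. Then $xx'$ becomes an edge with probability at least $\frac12\min(1,c(x,x')/d)$. By (3), every $X'\subseteq X$ contains at most $40k|X'|$ heavy pairs. So we can order $X$ so that each $x$ forms heavy pairs with a set $X_x$ of at most $80k$ later vertices. Also by (3), the sum of $c$ over the light pairs is at most $120k^2|X|$.

Hence at least half of the sets $N_y$ contain at most $\varepsilon^2k^2/10$ light pairs. In such a set, at most $\varepsilon k/5$ vertices have more than $\varepsilon k/2$ later light partners. So at least $\varepsilon k/4$ of its first $\varepsilon k/2$ vertices $x$ satisfy $|N_y\cap X_x|\ge(2+5\varepsilon)k$. Some $x$ therefore satisfies this for at least $\varepsilon k|Y|/(8|X|)$ vertices $y$.

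Apply Lemma 4.1 to $X_x$ and these singletons, obtaining $A$ and $Y'\subseteq Y$. As $|Y|/|X|$ is large, the ends of each edge of $F$ have at least $4k$ common neighbours in $Y'$.

It follows that $G[A\cup Y']$ is $k$-linked. Indeed, move the terminals lying in $Y'$ to distinct unoccupied neighbours in $A$, link in $F$, and replace the at most $2k$ edges used by paths through distinct unoccupied vertices of $Y'$. By Menger's theorem, a $2k$-connected graph with a $k$-linked subgraph is $k$-linked. This is a contradiction. ∎

An *$X$-petal* is a nonempty set $R\subseteq V\setminus X^*$ with $|N(R)\setminus X|\le\varepsilon k$.

**Lemma 4.3.** *For all constants $b,\ell\ge1$ there is a constant $N_0$ such that, if $|X|\le bk$, there are no $N_0$ disjoint $X$-petals of size at most $\ell k$.*

*Proof.* Suppose there are, with $N_0$ large. Put $\beta=\varepsilon/(2+2\log_2(\ell/\varepsilon))$ and $L=\lceil b/\beta\rceil$.

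*Trimming.* A petal induces minimum degree at least $3\varepsilon k$. While it has a cut of size less than $2\beta k$, delete the cut and keep a smallest component. Each step at least halves the order, and the minimum degree stays at least $2\varepsilon k$ until $\varepsilon k$ cut vertices have been deleted. So within $\log_2(\ell/\varepsilon)$ steps we reach a set $D_0$ inducing a $2\beta k$-connected graph.

Choose $X'\subseteq X$ maximising $|X'|-L|N(X')\cap D_0|$, and put $D=D_0\setminus N(X')$. This removes at most $\beta k$ vertices. So $G[D]$ is $\beta k$-connected and $|N(D)\setminus X|\le3\varepsilon k$. By maximality and Hall's theorem, there is a map $f_D:N(D)\cap X\to D$, at most $L$-to-one, with $f_D(x)$ adjacent to $x$.

By connectivity, Lemma 4.1 applies to the sets $D$. Take $A,\mathcal D',F,\mu$ from it, and put $m=|\mathcal D'|\ge\mu N_0$. A set $W$ *endangers* $x\in A$ if $f_D(x)\in W$ for at least $\mu m/4$ members $D\in\mathcal D'$. If $|W|\le4k$, then $W$ endangers at most $16Lk/(\mu m)\le\varepsilon k/L$ vertices.

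*Routing the terminals to $A$.* Take $2k$ disjoint paths from $S$ to $\bigcup\mathcal D'$, each stopping at its first vertex there. Let $W_0$ be their set of ends. Let $A'$ be the set of vertices of $A$ not endangered by $W_0$. Then $|N(D)\setminus A'|\le5\varepsilon k$ for all $D\in\mathcal D'$. Truncate each path at its first vertex in $A'$, if it has one.

Put $\lambda=\min(\beta/100,\varepsilon/(4L))$. Call $D$ *crowded* if $|D\cap W_0|>\lambda k$. At most $2/\lambda$ members are crowded. Every nonempty subset of a member $D$ has more than $2k$ neighbours in $D\cup A'$. So by Menger's theorem, the paths ending in crowded members extend through those members to distinct unoccupied vertices of $A'$.

Treat the remaining paths one at a time, starting with $W=W_0$. If a path ends at $v\in D$, choose an unoccupied $x\in N(D)\cap A'$ such that $f_D(x)\notin W$ and $f_D(x)\ne f_D(x')$ for every $x'$ currently endangered by $W$. This excludes at most $2k+2L\lambda k+\varepsilon k<(2+5\varepsilon)k$ vertices, so it is possible. Declare $x$ occupied, add $f_D(x)$ to $W$, and record that $v$ must be joined to $f_D(x)$ inside $D$.

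At the end, each $x\in A'$ has $f_D(x)\in W$ for at most $\mu m/4+1$ members $D$.

*Linking.* Link the $2k$ occupied vertices in $F[A']$ by paths of length at most two. For each edge $xx'$ used, at least $\mu m/3$ uncrowded members $D$ are adjacent to both ends and have $f_D(x),f_D(x')\notin W$. These are the *options* for the edge.

Divide the edges used into at most $\lambda k$ groups of size at most $3/\lambda$. Options for two edges *conflict* if they use the same $D$ and the edges either belong to one group or have intersecting images under $f_D$. Each option has at most $3/\lambda+4L$ conflicts. By (E), we can choose an option for every edge without conflicts.

Each uncrowded $D$ now has at most $2\lambda k$ disjoint pairs to join, which is possible by (B). This solves the linkage problem, a contradiction. ∎

## 5. Sets with relatively few neighbours

For a constant $M\ge1$, a nonempty set $U$ is *$M$-fat* if $|U|\ge M|N(U)|$. We note three facts.

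* The set $V\setminus S$ is $M$-fat.
* By connectivity, every $M$-fat set has at least $2Mk$ vertices.
* If $U$ is $2K$-fat, then at least half of $U$ lies outside $N(U)^*$. So $G[U]$ has density at least $\varepsilon k$, and hence a subgraph of minimum degree at least $\varepsilon k$.

Let $G\langle U\rangle$ be the graph on $N[U]$ formed by the edges meeting $U$. A *split* of $U$ of *order* $z$ is a set $Z$ of $z$ vertices together with a partition $U\setminus Z=U_1\cup U_2$ such that $G\langle U\rangle-Z$ has no $U_1$–$U_2$ path. Since $N(U_1)\cap N(U_2)\subseteq Z$,
$$|U_1|+|U_2|\ge|U|-z,\qquad |N(U_1)|+|N(U_2)|\le|N(U)|+2z.\tag{4}$$

**Lemma 5.1.** *Put $c=1/(40K)$. Let $U$ be $10K$-fat, with $u=|U|=mk$, where $m$ exceeds a sufficiently large constant. Then $U$ has a split of order at most $m^{-0.1}u$ with both parts of size at least $cu/3$.*

*Proof.* Put $H=G[N[U]]$ and $\beta=m^{-0.1}$. It suffices to find $Z$ with $|Z|\le\beta u$ such that every component of $H-Z$ contains at most $(1-c)u$ vertices of $U$. The components can then be grouped into the two parts.

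By (3), $G$ has no $K_{41k}$ minor. If $m>k^3$, then (D) gives such a set, of size $O(k^2m^{1/2})\le\beta u$. So assume $m\le k^3$, and suppose there is no such set.

*Claim.* If $|Z_0|\le\beta u/2$, then $H-Z_0$ has a connected subgraph $B$ of radius less than $m^{0.2}-1$ that misses at most $cu$ vertices of $U$.

Start with $Z=Z_0$. While the remaining graph has a vertex of degree at least $\varepsilon k$, consider the balls $B_i$ around that vertex in the remaining graph. Take the least $i\ge1$ with $|B_{i+1}|\le(1+\beta/4)|B_i|$. Then $i=O(\beta^{-1}\log m)$. Add $B_{i+1}\setminus B_i$ to $Z$, and remove $B_{i+1}$.

At the end $|Z|\le\beta u$, and the chosen balls are components of $H-Z$. The leftover vertices of $U$ lie in $Z^*$, so there are at most $K\beta u$ of them. The component containing more than $(1-c)u$ vertices of $U$ is therefore one of the balls. This proves the claim.

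Put $t=m^{0.4}$, $r=m^{0.3}k/4$ and $s=\varepsilon tk$. We construct $2r$ disjoint connected sets of size at most $m^{0.6}$. Their total size is at most $\beta u/2$. So at each step the claim gives a subgraph $B$ avoiding the earlier sets, and the next set can be chosen to contain any $t$ prescribed vertices of $B$.

For the first $r$ sets $T_i$, we also choose sets $N_i\subseteq U$ of size $s$, all of whose vertices have a neighbour in $T_i$. We ensure that no vertex lies in more than
$$\Lambda=20Krs/u=5K\varepsilon km^{-0.3}\ge2$$
of them. Build $N_i$ in $t$ steps. At each step let $X$ consist of $N(U)$, the part of $N_i$ already chosen, and the vertices lying in at least $\Lambda/2$ earlier sets $N_j$. Then $|X|\le3u/(10K)$, so there is a vertex in $(V(B)\cap U)\setminus X^*$. Prescribe it for $T_i$, and add $\varepsilon k$ of its neighbours outside $X$ to $N_i$.

For each of the last $r$ sets, the current $B$ satisfies
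$$\sum_i|N_i\cap V(B)|\ge rs-cu\Lambda=rs/2.$$
Choose $t$ independent random vertices of $U$, and prescribe those lying in $B$. As $ts\le u$, they meet $N_i$ with probability at least $t|N_i\cap V(B)|/(2u)$. So some choice is adjacent to at least $rts/(4u)=\varepsilon km^{0.1}/16\ge40k$ of the sets $T_i$. Contracting all $2r$ sets contradicts (3). ∎

**Lemma 5.2.** *For every constant $M\ge10K$ there is a constant $\ell$ such that every $2M$-fat set contains an $M$-fat set of size at most $\ell k$.*

*Proof.* Put $g(x)=x/(2M)+k^{0.05}x^{0.95}$. Choose a large constant $\ell_0$, so that $g(x)\le x/M$ for $x\ge\ell_0k$, and put $\ell=3\ell_0/c$. We may assume that the given set has more than $\ell k$ vertices. Take a minimal subset $U$ with $|U|\ge\ell_0k$ and $|N(U)|\le g(|U|)$. It is $M$-fat.

Suppose $u=|U|=mk>\ell k$. Split $U$ by Lemma 5.1, with order $z\le m^{-0.1}u$. Both parts have size at least $cu/3\ge\ell_0k$. Strict concavity of $x^{0.95}$ gives
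$$g(|U_1|)+g(|U_2|)\ge g(u)-2z+\Omega(m^{-0.05}u)\ge g(u)+2z.$$
By (4), one of the parts contradicts minimality. ∎

## 6. Random sampling

**Lemma 6.1.** *Let $p,\sigma>0$ be constants. Let $H$ be a graph, and let $U\subseteq V(H)$ satisfy $|N_H[U]|=O(k)$. Let $W$ contain each vertex independently with probability at least $p$. Let $\mathcal P$ be a family of $O(k)$ disjoint $B$–$B'$ paths. Assume that each of their subpaths avoiding $U$ has at most one vertex whose probability is less than 1.*

*Then, with probability $1-e^{-\Omega(k)}$, every set $Z$ meeting all $B$–$B'$ paths of $H[W]$ satisfies*
$$|Z|+|Y_Z|\ge p^3|\mathcal P|-\sigma k,$$
*where $Y_Z$ is the set of vertices of $U$ with fewer than $\sigma k$ neighbours in $W\setminus Z$.*

*Proof.* Consider sets $T_1,T_2\subseteq N_H[U]$ of size $O(\log k)$. Let $N_1$ consist of $B$ and the vertices of $U$ with a neighbour in $T_1$. Define $N_2$ similarly from $B'$ and $T_2$.

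Call a path of $\mathcal P$ *covered* if its vertices in $U$ all lie in $N_1\cup N_2$. In each covered path, fix a minimal $N_1$–$N_2$ subpath. It has no interior vertex in $U$, so it lies in $W$ with probability at least $p^3$. There are $e^{O(\log^2k)}$ choices of $T_1,T_2$. So with probability $1-e^{-\Omega(k)}$, for every choice, the number of these subpaths lying in $W$ is at least $p^3$ times the number of covered paths, minus $\sigma k$.

Given $Z$, greedily choose $T\subseteq (W\cap N_H[U])\setminus Z$ of size $O(\log k)$ containing a neighbour of every vertex of $U\setminus Y_Z$. Let $T_1$ be the part of $T$ reachable from $B$ in $H[W]-Z$, and let $T_2=T\setminus T_1$. At most $|Y_Z|$ paths are uncovered. Each fixed subpath lying in $W$ must meet $Z$, since otherwise $B'$ or $T_2$ would be reachable from $B$. ∎

A *$\delta$-cell* is a pair $(H,B)$, where $H$ is a subgraph of $G$ with $O(k)$ vertices and $B\subseteq V(H)$, such that:

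* every edge of $H$ has an end of degree at least $\delta k$ in $H$;
* no set of fewer than $\delta k$ other vertices separates two vertices of $B$ in $H$;
* $H[B]$ has a subgraph of minimum degree at least $\delta k$.

A set $W$ *$j$-connects* $B$ if the following holds for every list of at most $j$ pairs of distinct vertices of $B$, where a vertex may occur in several pairs. The pairs can be joined by paths whose interiors are disjoint, lie in $W$, and avoid all listed vertices.

**Lemma 6.2.** *Let $p,\delta>0$ be constants and $(H,B)$ a $\delta$-cell. Let $W$ contain each vertex of $H$ independently with probability $p$. Then whp $W$ $j$-connects $B$, where $j=p^3\delta k/100$.*

*Proof.* Let $U$ be the set of vertices of degree at least $\delta k$ in $H$. Whp each has at least $50j$ neighbours in $W$. Apply Lemma 6.1, with $\sigma k=j$, to the neighbourhoods of each nonadjacent pair $u,v\in B$. It shows that whp no $4j$ vertices meet all $N_H(u)$–$N_H(v)$ paths in $H[W]$. Also, whp $H[B\cap W]$ has a subgraph of minimum degree at least $50j$. By (A), it has a $12j$-connected subgraph $L$.

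Given a list, delete the listed vertices from $H[W]$. For each occurrence of a vertex in the list, add a copy of it joined to its remaining neighbours in $W$. What remains of $L$ is $10j$-connected. By the first paragraph, fewer than $2j$ vertices cannot separate a copy from a vertex of $L$. Use Menger's theorem to route all the copies disjointly to $L$, and apply (B). ∎

## 7. Large sets with O(k) neighbours

**Lemma 7.1.** *For all constants $b,M$ there are constants $M',\ell$ with the following property. If $U$ is $M'$-fat and $|X|\le bk$, then there is an $M$-fat set $B\subseteq U\setminus X$ of size at most $\ell k$ such that:*

1. *every nonempty $R\subseteq B$ satisfies $|N(R)\setminus X|>\varepsilon k$;*
2. *$(G\langle B\rangle-X,\,B)$ is an $(\varepsilon/4)$-cell.*

*Proof.* Assume $b\ge 1$ and $M\ge10K$. Put $M_1=4M(1+b/\varepsilon)$, and take $\ell$ from Lemma 5.2 for $M_1$.

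Remove from $U$ the set $X^*$ and the members of a maximal family of disjoint $X$-petals of size at most $\ell k$. By Lemmas 4.2 and 4.3, this removes $O(k)$ vertices, independently of $M'$. If $M'$ is large, the remainder is $2M_1$-fat. So it contains an $M_1$-fat set $U'$ of size at most $\ell k$. By maximality, $U'$ contains no $X$-petal, so all its subsets satisfy statement 1.

Take a minimal nonempty $B\subseteq U'$ with
$$|B|\ge M_1\bigl(|N(B)\setminus X|-3\varepsilon k/4\bigr).$$
Since $|N(B)\setminus X|>\varepsilon k$, we get $|B|\ge M_1|N(B)\setminus X|/4\ge M|N(B)|$.

Suppose $B$ has a split in $G-X$ of order $z<\varepsilon k/4$, with both parts nonempty. By minimality and (4), applied in $G-X$,
$$|B|-z<M_1\bigl(|N(B)\setminus X|+2z-3\varepsilon k/2\bigr)\le|B|-M_1\varepsilon k/4,$$
which is false. This gives the second cell condition. The first holds because $B$ avoids $X^*$, and the third because $B$ is $2K$-fat. ∎

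In the next lemma it is essential that $b_0$ does not depend on $M$.

**Lemma 7.2.** *There is a constant $b_0$ such that for every constant $M$ there is a constant $M'$ with the following property. Every $M'$-fat set $U$ of size $O(k)$ has a split of order at most $b_0k$ with both parts of size at least $Mk$.*

*Proof.* Put $\delta=\varepsilon/4$ and $g=\delta k/10800$. Choose a constant $t$ with $(t-1)g/4\ge20k$. Put
$$p=1/(3t^4),\qquad h=\lceil1/(p\varepsilon)\rceil,\qquad b_0=(3hK+2)/p^3.$$

Apply Lemma 7.1 once for each edge $e$ of $K_t$, each time taking $X$ to be the union of the vertex sets of the earlier cells. If $M'$ is large, this gives $\delta$-cells $(H_e,B_e)$ with disjoint $H_e\subseteq G\langle U\rangle$, $B_e\subseteq U$ and $|B_e|\ge(M+b_0)k$.

If $b_0k$ vertices separate two of the sets $B_e$ in $G\langle U\rangle$, we have the required split. So suppose that every two are joined by $b_0k$ disjoint paths in $G\langle U\rangle$.

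Colour the vertices of $N[U]$ independently. Use red and blue with probability $1/3$ each, and a colour $\{e,e'\}$ with probability $p$ for each pair of edges of $K_t$. Leave the other vertices uncoloured.

*Claim.* Whp the colour class $W$ of $\{e,e'\}$ contains $k$ disjoint $B_e$–$B_{e'}$ paths.

For each $y\in U$, fix a set $N_y$ of $(2+10\varepsilon)k$ neighbours. Whp $W$ contains at least a $p/2$ fraction of every union of $h$ sets $N_y$. Apply Lemma 6.1 in $G\langle U\rangle$ with $\sigma=p\varepsilon$. A separator $Z$ with $|Z|<k$ would have $|Y_Z|>3hKk$.

By Lemma 4.2, we could then choose $y_1,\dots,y_h\in Y_Z$ so that each $N_{y_i}$ has at least $4\varepsilon k$ vertices outside the earlier ones. Their union has at least $2ph\varepsilon k$ vertices in $W$, but also at most $|Z|+ph\varepsilon k$. This forces $|Z|\ge k$, and proves the claim.

Whp the blue part of each $B_e$ has a subgraph of minimum degree at least $\delta k/4$. By (C), it has a minor with at least $2g$ vertices and minimum degree at least half its order. By averaging, this minor has two disjoint families of $g$ branch sets with at least $g^2/2$ adjacencies between them. Assign one family to each end of $e$, and number each family from 1 to $g$.

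For each vertex $i$ of $K_t$, order the edges at $i$. For consecutive edges $e,e'$, take $g$ disjoint $B_e$–$B_{e'}$ paths of colour $\{e,e'\}$. Attach the ends of the $j$th path to the $j$th branch sets assigned to $i$ in $B_e$ and $B_{e'}$. Each cell needs at most $4g$ attachments, and by Lemma 6.2 whp its red vertices supply them.

We obtain a minor with $tg$ vertices and at least $\binom t2g^2/2$ edges. This contradicts (3). ∎

**Lemma 7.3.** *Put $b_1=6b_0$. For every constant $M$ there are constants $M'',\ell$ such that every $M''$-fat set contains a set $U$ with $Mk\le|U|\le\ell k$ and $|N(U)|\le b_1k$.*

*Proof.* Take $M'\ge\max(M,10K)$ from Lemma 7.2, and put $M''=4M'$. By Lemma 5.2, pass to a $2M'$-fat subset of size $O(k)$. Inside it, take a minimal $U$ with $|U|\ge Mk$ and $|U|\ge2M'(|N(U)|-3b_0k)$.

If $|N(U)|>6b_0k$, then $U$ is $M'$-fat and has a split as in Lemma 7.2. Minimality and (4) then give
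$$|U|-b_0k<2M'(|N(U)|-4b_0k)\le|U|-2M'b_0k,$$
which is false. ∎

## 8. Tubes

For a sequence of sets $V_i$, write $V[i,j]=V_i\cup\dots\cup V_j$. A *tube of length $L$*, with parameters $b$ and $\delta$, consists of disjoint *layers* $V_0,\dots,V_{L+1}\subseteq V\setminus S$ and a set $A$ disjoint from them, such that:

* **(T1)** $|A|\le bk$, every layer has at least $4k$ vertices, and the union $T$ of the layers satisfies $|N[T]|=O(k)$.
* **(T2)** For $1\le i\le L$, we have $N(V_i)\subseteq V_{i-1}\cup V_{i+1}\cup A$, and at most $bk$ vertices of $V_i$ have neighbours in $V_{i+1}$.
* **(T3)** For $1\le i\le j\le L$, there is a $\delta$-cell $(H,V[i,j])$ with $V(H)\subseteq V[i-1,j+1]$.

Merging consecutive layers, or discarding layers at either end, gives another tube.

We use Ramsey's theorem in the following form. Consider a function from the pairs of a sufficiently long interval of integers to $[0,bk]$. Then there are any prescribed number of indices, at least a prescribed distance apart, on whose pairs the function varies by at most a prescribed fraction of $k$. The required length is a constant.

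**Proposition 8.1.** *There are constants $b,\delta>0$ such that, for every constant $L$, the graph $G$ has a tube of length $L$ with these parameters.*

*Proof.* Put $b=b_1+1$, $m_0=\lceil8b_1/\varepsilon\rceil$ and $\delta=\varepsilon/(8(m_0+1))$. Choose constants $\lambda_1>\dots>\lambda_{m_0+1}=2$, each sufficiently large in terms of $L$ and the next one. Put $r=2\lambda_1+10$.

*Step 1: layers.* We find nonempty sets $V\setminus S\supseteq U_0\supseteq U_1\supseteq\cdots$ of size $O(k)$, with $|N(U_i)|\le b_1k$, such that every nonempty subset of $U_{i+1}$ has more than $\varepsilon k$ neighbours in $U_i$.

Obtain $U_0$ from Lemma 7.3. Given $U_i$, apply Lemma 7.1 with $X=N(U_i)$, and then Lemma 7.3 inside the resulting set, to obtain $U_{i+1}$. Choosing the fatness constants backwards, we can continue for any constant number of steps.

These properties pass to subsequences. By Ramsey's theorem, we may take $U_0,\dots,U_r$ so that the numbers $|N(U_i)\cap N(U_j)|$, for $i<j$, differ by at most $\varepsilon k/(2r)$. Put
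$$A=N(U_0)\cup\bigcup_{i<r}\bigl(N(U_i)\cap N(U_{i+1})\bigr),\qquad V_i=U_i\setminus(U_{i+1}\cup A),\qquad X_i=V_i\cap N(U_{i+1}).$$
Each intersection in the definition of $A$ contains $N(U_0)\cap N(U_r)$. Hence $|A\setminus N(U_0)|\le\varepsilon k/2$. It follows that the layers are nonempty, and that
$$|N(R)\setminus A|>\varepsilon k/2\quad\text{for every nonempty }R\subseteq U_1.\tag{5}$$

From now on all indices lie in $[1,r-2]$. By the definition of $A$, we have $N(V_i)\subseteq V_{i-1}\cup V_{i+1}\cup A$. Every edge between $V_i$ and $V_{i+1}$ meets $X_i$. By (5),
$$\text{if }|Z|\le\varepsilon k/4,\text{ then every component of }G[V[i,j]]-Z\text{ meets }V_i\cup V_j.\tag{6}$$
Call such a component *crossing* if it meets both $V_i$ and $V_j$.

*Step 2: isolating one crossing component.* Let $j\ge i+2$ and $|Z|\le\varepsilon k/4$, and let $C$ be the vertex set of a crossing component. The nonempty set $C\setminus(V_i\cup X_j)$ has all its neighbours in $A\cup Z\cup(C\cap(X_i\cup X_j))$. By (5), $|C\cap(X_i\cup X_j)|\ge\varepsilon k/4$. So there are at most $m_0$ crossing components.

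Take the largest $m\le m_0+1$ for which some interval $I$ of length $\lambda_m$ has at least $m$ crossing components after deleting a set $Z$ of at most $m\delta k$ vertices. The value $m=1$ is possible: apply (6) to the component of a vertex in the middle of an interval of length $2\lambda_1$. By the previous paragraph, $m\le m_0$.

Restrict the layers of $I$ to one of these crossing components, and add $Z$ to $A$. Then (5) still holds with $\varepsilon k/4$ in place of $\varepsilon k/2$, and (6) still holds within $I$.

Put $\lambda=\lambda_{m+1}$. Each of the other $m-1$ components crosses every subinterval of $I$. So maximality gives:
$$\text{after deleting at most }\delta k\text{ vertices, a subinterval of }I\text{ of length }\lambda\text{ has at most one crossing component.}\tag{7}$$

Remove a middle index from $I$. One of the two remaining intervals, say $J$, has a crossing component after every deletion of at most $\delta k$ vertices. Otherwise a vertex of the middle layer would contradict (6).

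*Step 3: cells.* Suppose $[i-\lambda-1,j+\lambda+1]\subseteq J$. Let $H$ consist of the edges of $G-A$ meeting $V[i-\lambda,j+\lambda]$. By (5), each edge of $H$ has an end of degree at least $\varepsilon k/4$.

Let $|Z'|<\delta k$. Some path $P$ crosses $[i-\lambda,j+\lambda]$ within these layers and avoids $Z'$. Let $v\in V_h\setminus Z'$, where $i\le h\le j$. By (6), a path from $v$ avoiding $Z'$ stays within $V[h-\lambda,h+\lambda]$ and crosses $[h-\lambda,h]$ or $[h,h+\lambda]$. By (7), $v$ is connected to $P$ in $H-Z'$. So $Z'$ separates no two vertices of $V[i,j]$.

Finally, $V[i,j]\setminus X_j$ has all its neighbours in $A\cup X_{i-1}\cup X_j$, and any three consecutive layers have at least $\varepsilon k/4$ vertices. So this set is $2K$-fat once $j-i$ exceeds a constant. Then $(H,V[i,j])$ is a $\delta$-cell.

Divide $J$ into $L+2$ sufficiently long intervals, and merge the layers in each. This gives the tube. ∎

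## 9. Linking in a tube

We now finish the proof of Theorem 2. Take $b,\delta$ from Proposition 8.1, and put
$$p=\varepsilon/4,\qquad\gamma=p^3\delta/100,\qquad\eta=\gamma/12,\qquad m=\lceil10/\gamma\rceil.$$
Let $L$ be large in terms of these constants. Choose $h$ with $(L+2)(1-p)^hb\le\eta/4$, and put $\eta'=\eta/(2h(L+2))$.

**Step 1: the vertices of $A$.** Take a very long tube. Apply Ramsey's theorem to the size of a maximum matching between $A$ and $V[i,j-1]$. We obtain $h(L+2)$ consecutive groups of layers, called *slices*, with union $T$, such that the matching number of each slice is within $\eta'k$ of that of $T$.

Let $A_0\cup Y$ be a minimum vertex cover of the $A$–$T$ edges, with $A_0\subseteq A$ and $Y\subseteq T$. By König's theorem, each slice has matching number at least $|A_0|+|Y|-\eta'k$. So each slice contains all but at most $\eta'k$ vertices of $Y$, which gives $|Y|\le2\eta'k\le\eta k$. Fix a maximum matching for each slice. It covers all but at most $\eta'k$ vertices of $A_0$. Thus all but at most $\eta k/2$ vertices of $A_0$ are matched into every slice.

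Merge the slices, $h$ at a time, to obtain a tube $V_0,\dots,V_{L+1}$ with union $T$.

**Step 2: colouring.** Colour each vertex of $T$ independently, red with probability $p$ and blue with probability $p$. All other vertices of $G$ are white. Let $G'$ be the subgraph induced by the white vertices. With positive probability all of the following hold.

1. There is $A_1\subseteq A_0$ with $|A_0\setminus A_1|\le\eta k$ that has a matching into the red vertices of each layer.
2. For $1\le i\le j\le L$, the red vertices of $V[i-1,j+1]$ $\gamma k$-connect $V[i,j]$. So do the blue vertices.
3. Every layer has at least $2k$ white vertices.
4. No set of fewer than $2k$ other vertices separates a terminal from a white vertex of $T$ in $G'$.

Property 1 has probability at least $1/2$, by the choice of $h$ and Markov's inequality. Properties 2 and 3 hold whp, by Lemma 6.2 and the Chernoff bound.

For property 4, take $s\in S$ and $v\in T$. Apply Lemma 6.1 in $G$, with $U=T$ and $\sigma=\varepsilon$, to the white set and $(2+10\varepsilon)k$ disjoint $N(s)$–$N(v)$ paths. Whp every vertex of $T$ has at least $(2+\varepsilon)k$ white neighbours, so $Y_Z$ is empty whenever $|Z|<2k$. Since $(1-2p)^3(2+10\varepsilon)-\varepsilon>2$, a union bound over $s,v$ gives property 4 whp.

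**Step 3: strands.** For $1\le i<j\le L$, let $c(i,j)\le bk$ be the maximum number of disjoint white $V_i$–$V_j$ paths within $V[i,j]$. By Ramsey's theorem, there are $i_1<i_2<i_3<i_4$ with $i_3-i_2>12m$ and
$$c(i_1,i_2),\ c(i_3,i_4)\le c(i_1,i_4)+\eta k.$$
Let $Z^-\subseteq V[i_1,i_2]$ and $Z^+\subseteq V[i_3,i_4]$ be the corresponding minimum separators.

Take $c(i_1,i_4)$ disjoint white paths crossing $[i_1,i_4]$. Each contains a $Z^-$–$Z^+$ subpath with no interior vertex in $Z^-\cup Z^+$. Fix one such subpath in each, and call them *strands*. A strand has a *left end* in $Z^-$ and a *right end* in $Z^+$. All but at most $2\eta k$ vertices of $Z^-\cup Z^+$ are strand ends.

Delete $Z^-\cup Z^+$ from the white graph on $V[i_1,i_4]$, and let $R$ be the union of the components meeting $V[i_2+1,i_3-1]$. Then $|R|\ge2k$, $R$ contains the interiors of all strands, and $R$ avoids $V_{i_1}\cup V_{i_4}$. So $N_{G'}(R)\subseteq Z^-\cup Z^+\cup A$.

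**Step 4: bringing in the terminals.** By property 4 and Menger's theorem, $G'$ has $2k$ disjoint paths from $S$ to $R$, each stopping at its first vertex in $R$. Call the strand ends and the vertices of $A_1$ *ports*. Truncate each path at its first port, if it has one. Place a *token* at the end of each path. It remains to join the tokens of mates.

A path with no port ends in $Y$, or passes through $A_0\setminus A_1$, or passes through a vertex of $Z^-\cup Z^+$ that is not a strand end. So at most $4\eta k$ tokens lie in $R$. Call them *stray*. All other tokens are at ports. The $2k$ paths are white, and they meet $R$ and the ports only at their tokens.

Call a pair *bad* if one of its tokens is stray or lies on a strand containing a stray token. There are at most $12\eta k=\gamma k$ bad pairs. Move each of their tokens in $A_1$ to its red matching partner in $V_1$. All tokens of bad pairs now lie in $V[1,L]$. Join these pairs through blue vertices, using property 2.

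Every remaining token is at a left end, at a right end, or in $A_1$. Below we use only strands carrying such a token, and we use a strand end only if such a token occupies it. We therefore avoid the paths of the bad pairs.

**Step 5: joining the other pairs.** Choose $3m$ disjoint intervals $[i-1,i+2]$ in $[i_2+1,i_3-1]$. Call them *stations*, and order them from left to right. At station $[i-1,i+2]$, the *entry* of a strand is its first vertex in $V_i$, and its *exit* is its first vertex in $V_{i+1}$. Along each strand, entries and exits alternate in the order of the stations.

By property 2, each station can join any $\gamma k$ pairs of vertices of $V[i,i+1]$ through its own red vertices.

*Pairs with no token at a right end.* Distribute these evenly among the first $m$ stations. A token at a left end follows its strand to the entry at its station. A token in $A_1$ steps to its red partner in the layer $V_i$ of its station. Join the two tokens there.

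*Pairs with a token at a right end and none at a left end.* Treat these in the same way at the last $m$ stations. Tokens at right ends travel backwards to exits.

*Pairs with one left and one right token.* Let $\Sigma$ be the set of at most $2k$ strands carrying their tokens. Choose a permutation $\pi$ of $\Sigma$ that sends the strand of each of these left tokens to the strand of its mate. It is a product of fewer than $2k$ transpositions. Hence $\pi=\pi_m\circ\dots\circ\pi_1$, where each $\pi_j$ moves at most $2\lceil2k/m\rceil\le\gamma k$ strands.

At the $j$th of the middle $m$ stations, consider each strand $Q$ moved by $\pi_j$. Discard its part between entry and exit, and join its entry to the exit of $\pi_j(Q)$ through red vertices. Following the resulting disjoint paths, each left token reaches its mate.

The three classes of pairs use different stations and disjoint parts of the strands. Together with Step 4, their paths solve the linkage problem. This contradiction proves Theorem 2. With Section 3, it also proves Theorem 1. ∎
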